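# Sharp Strichartz estimates for the Wave Equation on Subextremal Kerr Spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish a weighted-$L^2$ decay estimate for waves near the trapped set of a Kerr black hole. It leads to global Strichartz estimates without loss, for all admissible exponents and all rotation parameters $|a|<M$.

## 1. Introduction

Let $g$ be the Kerr metric of mass $M$ and rotation parameter $a$, with $|a|<M$. We study the Cauchy problem
$$\Box_g u=F,\qquad u(0)=u_0,\quad \partial_tu(0)=u_1 \tag{1}$$
outside the event horizon. This is the basic linear model for perturbations of a rotating black hole. In Boyer–Lindquist coordinates, the dual metric multiplied by $\rho^2=r^2+a^2\cos^2\theta$ is
$$\Delta\xi_r^2-Z(r)+\xi_\theta^2+\frac{(a\tau\sin^2\theta+\xi_\phi)^2}{\sin^2\theta},\qquad Z(r)=\frac{((r^2+a^2)\tau+a\xi_\phi)^2}{\Delta}. \tag{2}$$
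Here $\Delta=r^2-2Mr+a^2$, and the horizon is at its larger root $r_+$.

On Minkowski space $\mathbb R^{1+3}$ one has the Strichartz estimates
$$\|\partial u\|_{L^p_t\dot H^{-s}_q}\lesssim\|\partial u(0)\|_{L^2}+\|F\|_{L^1_tL^2} \tag{3}$$
for $\frac1p+\frac1q\le\frac12$, $q<\infty$ and $s=\frac32-\frac1p-\frac3q$. The pair $(p,q)$ is called *sharp* when $\frac1p+\frac1q=\frac12$. The sharp estimates imply the others by Sobolev embedding.

On a black hole the difficulty is trapping. A wave of frequency $1/h$ can stay near the photon orbits for a time $\log(1/h)$, so adding up local estimates loses a power of this logarithm. Marzuola, Metcalfe, Tataru and Tohaneanu [13] proved (3) on Schwarzschild for non-sharp pairs, where the loss can be absorbed. Tohaneanu [20] extended their result to $|a|\ll M$. To our knowledge the sharp pairs, including the classical pair $p=q=4$, have remained open even for $a=0$. We also know of no proof of (3) in the whole subextremal range.

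**Theorem 4 below proves (3) for every admissible pair and every $|a|<M$.**

Estimates without loss are known for certain *hyperbolic* trapped sets, by work of Burq, Guillarmou and Hassell [2], Lafontaine [12], and Huang, Sogge, Tao and Zhang [9]. Those proofs use pointwise bounds for the propagator over logarithmic times. The trapped set of Kerr is only *normally* hyperbolic [7, 21], and its geodesics have conjugate points, so the free $L^1$–$L^\infty$ bound is not available.

We use instead two devices. The first comes from the work of Burq, Planchon, Stalker and Tahvildar-Zadeh [3] on the inverse-square potential, which builds on Rodnianski and Schlag [19]. It is to treat the difference between two flows as a source in Duhamel's formula, and to control it by one spacetime $L^2$ estimate for each flow. Our second flow is a propagator truncated to a neighborhood of the trapped set.

The second device, which resembles an argument in [3, §3.1], is to prove weighted-$L^2$ decay by applying an uncertainty principle to an evolved position operator, and then to convert it into decay in Lebesgue norms. Our weights have width $h^{1/2}$ and arbitrary centers. The conversion is made by a refined Strichartz inequality for variable coefficients, and caustics never have to be analyzed.

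Section 2 contains the weighted-$L^2$ estimates. Section 3 proves the refined inequality, deduces (3), and closes with a nonlinear application.

### 1.1 Notations

We replace $t,\phi$ by $t+c_1(r),\phi+c_2(r)$ so that $g$ extends smoothly across the future horizon and the slices $t=\text{const}$ are spacelike. The functions $c_1,c_2$ vanish for $r\ge r_0$, where $r_0>r_+$ is close to $r_+$. Each slice is identified with $\Sigma=\{x\in\mathbb R^3:|x|\ge r_+\}$, and $\partial=(\partial_t,\nabla_x)$. The space $\dot H^s_q(\Sigma)$ is the restriction to $\Sigma$ of $|D|^{-s}L^q(\mathbb R^3)$. Time runs over $[0,\infty)$ unless stated otherwise.

On a compact manifold $X$ we use a semiclassical quantization $\operatorname{Op}$ that sends real symbols to self-adjoint operators. Suppose $f_1,f_2$ are supported in a fixed compact set and have $C^k$ norms at most $L$, with $k$ fixed and large. Then, in operator norm on $L^2$ (see [22]),
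$$\begin{gathered}\|\operatorname{Op}f_1\|\le\sup|f_1|+O(hL),\qquad \operatorname{Op}f_1\operatorname{Op}f_2=\operatorname{Op}(f_1f_2)+O(hL^2),\\ i[\operatorname{Op}f_1,\operatorname{Op}f_2]=h\operatorname{Op}\{f_1,f_2\}+O(h^2L^2).\end{gathered}\tag{4}$$
Egorov's theorem holds for bounded times with error $O(hL)$.

We write $\mathcal A$ for the semiclassical operators of order zero that are microlocalized in a compact subset of $T^*X\setminus0$. The parameter $h$ is small and dyadic. A quantity is $O^*(h^\gamma)$ if it is at most $h^\gamma c_h$ with $\sum_hc_h^2\lesssim1$. Thus $\|Kw\|_{L^2}=O^*(h^\gamma)$ whenever $K\in\mathcal A$ and $\|w\|_{H^\gamma}\lesssim1$.

## 2. Weighted-$L^2$ estimates

### 2.1 Local energy decay and the half-wave equations

Let $u$ solve (1) with $F=0$ and with smooth compactly supported data such that $\|\partial u(0)\|_{L^2}=1$. Dafermos, Rodnianski and Shlapentokh-Rothman [6, Theorem 3.1] proved that there is an interval $[r_1,r_2]\subset(r_+,\infty)$ such that, for every $R$,
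$$\|\partial u\|_{L^\infty L^2}+\|u\|_{L^2L^2(r<R)}+\|\partial u\|_{L^2L^2(r<R,\ r\notin[r_1,r_2])}\lesssim1. \tag{5}$$
Their time function differs from ours by a bounded function of $r$, which does not affect (5). We extend the data slightly inside the horizon. The red-shift estimate [5] then extends (5) to $r>r_e$ for some $r_e<r_+$.

We may assume that $(r_1,r_2)$ contains the radii of all photon orbits and that $r_0<r_1$. Fix $\zeta\in C_c^\infty((r_0,\infty))$ equal to $1$ near $[r_1,r_2]$.

The operator $\rho^2\Box_g$ is symmetric for the measure $dt\,dr\,d\omega$. Put
$$A=\frac{(r^2+a^2)^2}{\Delta}-a^2\sin^2\theta>0,\qquad b=\frac{2Mar}{A\Delta}D_\phi .$$
Completing the square in (2) gives
$$A^{-1/2}\rho^2\Box_gA^{-1/2}=(D_t+b)^2-Q,$$
where $Q$ is a symmetric second-order operator in $(r,\omega)$ with positive principal symbol. Extend $b$ and $Q$, with these properties, from a neighborhood of $\operatorname{supp}\zeta$ to $X=S^1\times S^2$. Extend $r$ to a smooth function on $X$. For a large constant $C$, set
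$$\Lambda=(Q+C)^{1/2},\qquad c=(2\Lambda)^{-1}[b,\Lambda].$$
Choose a smooth function $\eta_0(t)$ equal to $0$ for $t\le0$ and to $1$ for $t\ge1$, and define
$$v=A^{1/2}\eta_0\zeta u,\qquad w_\pm=\Lambda^{-1/2}(D_t+b\pm\Lambda+c)v .$$

**LEMMA 2.1.** *The functions $w_\pm$ are bounded in $L^\infty H^{1/2}\cap L^2H^{-1/2}$, and*
$$(D_t+b\mp\Lambda)w_\pm=G_0+G_1+G_2. \tag{6}$$
*Here $G_0$ and $G_1$ are bounded in $L^2H^{1/2}$, $G_0$ is supported in $0\le t\le1$, and $G_1$ is supported away from $[r_1,r_2]\times S^2$. If*
$$\|w_+\|_{L^2H^{\gamma-1/2}}+\|w_-\|_{L^2H^{\gamma-1/2}}\lesssim1, \tag{7}$$
*then $G_2$ is bounded in $L^2H^{\gamma+1/2}$.*

*Proof.* Write $Y=D_t+b$, and let $\Psi^m$ denote classical operators of order $m$ on $X$. By (5), $(Y^2-Q)v$ is a sum of two terms bounded in $L^2L^2$. One is supported in $0\le t\le1$ and the other in $\operatorname{supp}\zeta'$.

Pair this equation with $\Lambda^{-2}v$ on $[0,T]$ and integrate by parts. Since $v$ is bounded in $L^2L^2$ and the energy is bounded, $Yv$ is bounded in $L^2H^{-1}$. This gives the bounds on $w_\pm$.

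The choice of $c$ gives
$$(Y\mp\Lambda-c)(Y\pm\Lambda+c)=Y^2-Q+\Psi^0,$$
$$\Lambda^{-1/2}(Y\mp\Lambda-c)\Lambda^{1/2}=Y\mp\Lambda+\Psi^{-1}.$$
Also $v=\frac12\Lambda^{-1/2}(w_+-w_-)$. So the left side of (6) equals $\Lambda^{-1/2}(Y^2-Q)v+\Psi^{-1}(w_+,w_-)$. The support statements follow from the pseudolocality of $\Lambda^{-1/2}$, after moving a smooth term into $G_2$. $\Box$

### 2.2 The trapped set

Both signs are treated in the same way. We write $w=w_\pm$, $P=b\mp\Lambda$ and $U(t)=e^{-itP}$, which is unitary. Let $\lambda$ be the principal symbol of $P$, and let $\Phi_t$ be its Hamiltonian flow. Over $\operatorname{supp}\zeta$ this is the null geodesic flow of Kerr, parametrized by $t$. Let $\Gamma\subset T^*X\setminus0$ be the set of points whose entire trajectory stays over $\operatorname{supp}\zeta$.

The following description is due to Wunsch and Zworski [21] for small $a$, and to Dyatlov [7, §3] for all $|a|<M$.

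**PROPOSITION 1.** *The set $\Gamma$ is a closed conic submanifold lying over $(r_1,r_2)\times S^2$, and $\lambda\ne0$ on $\Gamma$. Near $\Gamma$ there are smooth functions $\varphi_\pm$ and $\nu_\pm>0$ with*
$$\Gamma=\{\varphi_+=\varphi_-=0\},\qquad\{\lambda,\varphi_\pm\}=\mp\nu_\pm\varphi_\pm,\qquad\{\varphi_+,\varphi_-\}\ne0.$$
*On compact invariant subsets of $\Gamma$, one has $\|d\Phi_t|_{T\Gamma}\|\le C_\epsilon e^{\epsilon|t|}$ for every $\epsilon>0$.*

Explicitly, put $\tau=-\lambda$ in (2), and let $r_*(\tau,\xi_\phi)$ be the nondegenerate minimum point of $Z$. Then $\varphi_\pm$ are the two functions
$$\xi_r\pm\operatorname{sgn}(r-r_*)\sqrt{(Z(r)-Z(r_*))/\Delta},$$
in the appropriate order. Since $\partial_{\xi_r}\lambda=0$ on $\Gamma$, we have
$$\partial_{\xi_r}\varphi_\pm=1\quad\text{on }\Gamma. \tag{8}$$

**LEMMA 2.2.** *Let $K\in\mathcal A$ be microlocalized away from $\Gamma$, and let $y=h^{-1/2}Kw$. Then $y$ and $(D_t+P)y$ are $O^*(1)$ in $L^2L^2$.*

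*Proof.* By a partition of unity, we may assume that some $\Phi_s$ carries the wavefront set of $K$ off $\operatorname{supp}\zeta$. Duhamel's formula gives
$$Kw(t)=KU(-s)w(t+s)-i\int_0^sKU(-s')(G_0+G_1+G_2)(t+s')\,ds'.$$
The first term is $O(h^\infty)$ in $L^2L^2$, by Egorov's theorem and the support of $v$. The second is $O^*(h^{1/2})$, by Lemma 2.1 with $\gamma=0$. This bounds $y$. The same argument applied to $[P,K]$, together with (6), bounds $(D_t+P)y$. $\Box$

**LEMMA 2.3.** *Every compact invariant set $\Gamma_0\subset\Gamma$ has a neighborhood $\mathcal U$, and there are $\sigma_0,c>0$, with the following property. If $\sigma\ge\sigma_0$ and a trajectory stays in $\mathcal U$ during $[0,\sigma]$, then at its initial point*
$$|\{r\circ\Phi_\sigma,r\}|\ge ce^{c\sigma}.$$

*Proof.* Near $\Gamma_0$, write tangent vectors as $\alpha H_{\varphi_+}+W$ with $d\varphi_-(W)=0$. Along $\Gamma_0$ this splitting is invariant and $|\alpha|$ grows exponentially. The component $W$ grows at most subexponentially, because $\ker d\varphi_-=T\Gamma\oplus\mathbb RH_{\varphi_-}$ and the last line is invariant and contracted.

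By (8), the vector $\partial_{\xi_r}$ lies in a cone $|W|\le C_0|\alpha|$. Also by (8), $|dr|\gtrsim|\alpha|$ on a smaller cone $|W|\le c_0|\alpha|$.

For $\sigma_0$ large and $s\in[\sigma_0,2\sigma_0]$, the map $d\Phi_s$ at points of $\Gamma_0$ sends the large cone strictly inside the small one, and multiplies $|\alpha|$ by more than $2$. By continuity this remains true in a neighborhood $\mathcal U$. Iterating gives the lower bound for $dr(d\Phi_\sigma\partial_{\xi_r})$, which is the Poisson bracket in question. $\Box$

### 2.3 Weighted decay near the trapped set

Let $B=\beta(h\Lambda)$, with $0\le\beta\le1$, be a Littlewood–Paley projection. We also write $\beta$ for its symbol. Fix $t_0>0$ small enough for §3.1. We choose cutoffs in the following order.

- Let $\mathcal N$ be a small conic neighborhood of $\Gamma$ lying over $(r_1,r_2)\times S^2$.
- Let $\psi\in C_c^\infty(T^*X\setminus0)$ be a function of $\lambda$ on $\mathcal N$, equal to $1$ near $\Gamma\cap\operatorname{supp}\beta$. Then $\Gamma_0=\Gamma\cap\operatorname{supp}\psi$ is compact and invariant.
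- Let $\mathcal U\Subset\mathcal N$ be given by Lemma 2.3. We take it so small that $\nu_\pm$ and $|\{\varphi_+,\varphi_-\}|$ are bounded below on it.
- Let $0\le\chi,\chi_1\le1$ be cutoffs with $\chi=1$ near $\Gamma_0$. For all $|s|\le2t_0$ we require that $\chi_1=1$ near $\Phi_s(\operatorname{supp}\chi)$ and that $\Phi_s(\operatorname{supp}\chi_1)\subset\mathcal U$.

Truncating the spectrum of $\operatorname{Op}\chi$ gives a self-adjoint operator $\widehat\chi=\operatorname{Op}\chi+O(h)$ with $0\le\widehat\chi\le1$. The *truncated propagator* is the contraction
$$V=\widehat\chi\,U(t_0).$$

**THEOREM 1.** *There are $c,C,\epsilon>0$ such that, for small $h$,*
$$\sum_{N\ge0}\|(1-\widehat\chi)V^{*N}f\|^2\le\|f\|^2, \tag{9}$$
$$\|V^N\|\le2\exp\Big(-\frac{cN}{\log(1/h)}\Big). \tag{10}$$
*Moreover, for $0\le N\le\epsilon\log(1/h)$, for $s,t\in[0,t_0]$, and for all values $r',r''$ of $r$,*
$$\Big\|\Big\langle\frac{r-r'}{\sqrt h}\Big\rangle^{-1}BU(t)V^NU(-s)B\Big\langle\frac{r-r''}{\sqrt h}\Big\rangle^{-1}\Big\|\le Ce^{-cN}. \tag{11}$$

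Estimate (10) is a form of the logarithmic bound of [17, 21]. Our proof of it borrows from Dyatlov [8] the idea of quantizing $\varphi_\pm$. The estimate that removes the loss is (11). Both follow from an uncertainty principle in the spirit of the Putnam–Kato commutator theorem.

**LEMMA 2.4.** *Let $f_1,f_2,m$ be real symbols as in (4), with $C^k$ norms at most $L\ge1$. Suppose that $|m|\le1$ and that $|\{f_1,f_2\}|\ge\kappa\ge1/L$ on $\operatorname{supp}m$. Put $F_i=\operatorname{Op}f_i$. If $h\le\alpha\le1$ and $hL^C\le1$, then*
$$\big\|\langle F_1/\alpha\rangle^{-1}\operatorname{Op}(m)\langle F_2/\alpha\rangle^{-1}\big\|^2\lesssim\frac{\alpha}{\sqrt{\kappa h}}+L^C\Big(\sqrt\alpha+\frac h\alpha\Big).$$

*Proof.* Put $K=\operatorname{Op}m$, $E=\langle F_2/\alpha\rangle^{-1}$ and $W_s=e^{isF_1/\alpha}$. The left side is at most
$$\tfrac12\int e^{-|s|}\|EK^*W_sKE\|\,ds.$$
Let $J=\operatorname{Op}\{f_2,f_1\}$. We have
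$$[F_2,W_s]=\alpha^{-1}\int_0^sW_{s-s'}\,i[F_2,F_1]\,W_{s'}\,ds',$$
and the same formula shows that $\|[J,W_s]\|\lesssim L^C|s|h/\alpha$. Hence
$$W_sJ=\frac{\alpha}{sh}[F_2,W_s]+O(L^C\langle s\rangle h/\alpha).$$
Let $K_1=\operatorname{Op}(m/\{f_2,f_1\})$. By (4), $K=JK_1+O(hL^C)$, and
$$\|K_1\|\lesssim\kappa^{-1}+hL^C,\qquad\|F_2KE\|\lesssim\alpha+hL^C,\qquad\|F_2K_1E\|\lesssim\alpha\kappa^{-1}+hL^C.$$
It follows that
$$\|EK^*W_sKE\|\lesssim\min\Big(1,\frac1{|s|}\Big(\frac{\alpha^2}{\kappa h}+\alpha L^C\Big)\Big)+L^C\langle s\rangle\frac h\alpha .$$
Use $\min(1,x)\le\sqrt x$ and integrate in $s$. $\Box$

*Proof of Theorem 1.* Since $0\le\widehat\chi\le1$, we have $\|V^*f\|^2+\|(1-\widehat\chi)f\|^2\le\|f\|^2$. Iterating gives (9).

For (10), put $\Theta_\pm=\operatorname{Op}(\chi_1\varphi_\pm)$. Proposition 1 and Egorov's theorem give
$$\Theta_+V=U(t_0)\operatorname{Op}(m_+)\Theta_++O(h),\qquad V\Theta_-=\Theta_-\operatorname{Op}(m_-)U(t_0)+O(h),$$
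with $\sup|m_\pm|<1$. Therefore
$$\|\Theta_+V^N\|+\|V^N\Theta_-\|\lesssim e^{-cN}+h.$$
Take $\alpha=h^{3/4}$, and let $N$ be about a large constant times $\log(1/h)$. Then $\langle\Theta_+/\alpha\rangle V^N$ and $V^N\langle\Theta_-/\alpha\rangle$ are uniformly bounded.

Choose $m$ equal to $1$ on $\operatorname{supp}\chi$ and supported in the interior of $\{\chi_1=1\}$. Then $V^{2N}=V^N\operatorname{Op}(m)V^N+O(h)$, and Lemma 2.4 gives $\|V^{2N}\|\lesssim h^{1/8}$. Since $V$ is a contraction, (10) follows.

For (11), put $\sigma=Nt_0+t-s$. We may assume that $N\ge1$ and $\sigma\ge\sigma_0$. Applying (4) and Egorov's theorem to one factor at a time, we get
$$BU(t)V^NU(-s)B=U(\sigma)\operatorname{Op}(m)+O(he^{CN}),\qquad m=\beta\,(\beta\circ\Phi_\sigma)\prod_{j=1}^N\chi\circ\Phi_{jt_0-s}.$$
Indeed, every intermediate symbol has $C^k$ norm at most $e^{CN}$ and is supported in a fixed compact set. The remaining factors are contractions, so the errors simply add.

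The symbol $m_1=\prod_{j=0}^N\chi_1\circ\Phi_{jt_0}$ equals $1$ near $\operatorname{supp}m$. Trajectories starting in its support stay in $\mathcal U$ during $[0,\sigma]$. Set
$$f_1=m_1\,(r\circ\Phi_\sigma-r'),\qquad f_2=m_1\,(r-r'').$$
The same step-by-step argument gives
$$\|F_1U(-\sigma)f\|\lesssim\|(r-r')f\|+he^{CN}\|f\|,$$
$$\|F_2f\|\lesssim\|(r-r'')f\|+he^{CN}\|f\|.$$
For $\epsilon$ small we have $he^{CN}\le\sqrt h$. So it suffices to bound $\langle F_1/\sqrt h\rangle^{-1}\operatorname{Op}(m)\langle F_2/\sqrt h\rangle^{-1}$.

By Lemma 2.3, $|\{f_1,f_2\}|\gtrsim e^{cN}$ on $\operatorname{supp}m$. Lemma 2.4 with $\alpha=\sqrt h$ then bounds the squared norm by a constant times $e^{-cN/2}+e^{CN}h^{1/4}$. After decreasing $\epsilon$ and $c$, this proves (11). $\Box$

## 3. Strichartz estimates

Throughout this section $(p,q)$ is sharp, and $2<p<\infty$ unless stated otherwise.

### 3.1 A refined estimate for short times

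Equip $\mathbb R\times X$ with the Lorentzian metric whose wave operator has the same principal part as $(D_t+b)^2-Q$. For $|t-t'|\le t_0$, the Lax parametrix and stationary phase (see [15]) give the standard bound
$$|BU(t-t')B(x,x')|\lesssim h^{-2}|t-t'|^{-1}\langle d/h\rangle^{-1}. \tag{12}$$
Here $d$ is the distance from $x$ to the section at time $t$ of the light cone of $(t',x')$.

It is convenient to put
$$\mathcal Sf(t)=hBU(t)f,\qquad0\le t\le t_0,$$
and to take norms of $\mathcal Sf$ with respect to $dt$ and $h^{-2}dx$. Write $\mu$ for the product of these two measures, and $\|\cdot\|_{p,q}$ for the mixed norm. Then (12) and the usual $TT^*$ argument give
$$\|\mathcal Sf\|_{p,q}=h^{2/p}\|BU(t)f\|_{L^p([0,t_0];L^q(X))}\lesssim\|f\|. \tag{13}$$
We measure concentration by
$$\|f\|_*=\sup\big\{\|BU(t)f\|_{L^2(D)}:\ 0\le t\le t_0,\ D\subset X\text{ a ball of radius }\sqrt h\big\}.$$

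**THEOREM 2.** *There is $\vartheta>0$, depending on $p$, such that*
$$\|\mathcal Sf\|_{p,q}\lesssim\|f\|^{1-\vartheta}\|f\|_*^\vartheta$$
*uniformly in $h$.*

Refinements of this kind are known for constant coefficients [16, 18] and for Schrödinger operators with potentials [10]. We give a direct proof based on intersecting three light cones. It is modelled on the use of Marstrand's three-circle lemma by Kolasa and Wolff [11].

Consider a metric with $g^{tt}=-1$ that is sufficiently close in $C^k$ to the Minkowski metric on a large ball. Let $z_i=(t_i,x_i)$, $i=1,2,3$, be points well inside this ball, with forward light cones $C_i$. For $z$ near $C_i$, let $S_i(z)$ be the number $s$ such that $z$ lies on the forward cone of $(t_i+s,x_i)$. Let $n_i(z)\in S^2$ be the direction of the generator of that cone through $z$, in a fixed smooth orthonormal frame of the time slices.

**LEMMA 3.1.** *Let $\eta,\omega_0\in(0,1]$ and $\kappa\ll\omega_0$. Suppose the times $t_i$ differ pairwise by at least $\eta$. Then the set of $z=(t,x)$ satisfying*
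$$1\le t-t_i\le2,\qquad|S_i(z)|\le\kappa,\qquad|n_i(z)-n_j(z)|\ge\omega_0\quad(\text{all }i\ne j)$$
*has volume $\lesssim\eta^{-2}\kappa^3\omega_0^{-2}$.*

*Proof.* Decompose the set dyadically and relabel the points, so that
$$|n_2-n_1|\sim\omega_2,\qquad|n_3-n_1|\sim\omega_3,\qquad\omega_0\lesssim\omega_2\lesssim\omega_3\lesssim|n_2-n_3|.$$
Projecting onto $C_1$ moves points by $O(\kappa)$ and preserves these conditions up to constants. We will show that the projected set has three-dimensional measure $\lesssim\eta^{-2}\kappa^2\omega_3^{-2}$. Multiplying by $\kappa$ and summing over $\omega_2,\omega_3$ then proves the lemma.

Parametrize $C_1$ by its generators $z(t,\varpi)$, $\varpi\in S^2$. Put $f_i(t,\varpi)=S_i(z(t,\varpi))$ for $i=2,3$. Since $dS_i$ is null,
$$\partial_tf_i=\tfrac12k_i|n_i-n_1|^2,\qquad\nabla_\varpi f_i=-k_iJ^Tn_i. \tag{14}$$
Here $k_i\sim1$ is smooth, and $J=\partial_\varpi z$ is a uniformly invertible map onto $n_1^\perp$.

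Both $n_i$ and $n_1$ are direction fields of geodesics, so along the generators of $C_1$ we have $|\partial_t(n_i-n_1)|\lesssim|n_i-n_1|$. Also $|\nabla_\varpi(n_i-n_1)|\lesssim1$.

Around a point of the set, take a box of size $c$ in $t$ and $c\omega_2$ in $\varpi$, with $c$ small. On this box the three distances $|n_i-n_j|$ keep their sizes. By (14), the functions $f_2/\omega_2^2$ and $f_3/\omega_3^2$ have bounded first and second derivatives in the variables $(t,\varpi/\omega_2)$. Their $t$-derivatives are of size $1$.

Up to the linear map $-J^T$, the vector $\nabla_\varpi f_i/\partial_tf_i$ is the stereographic projection of $n_i$ from the pole $n_1$. Hence
$$\omega_2\Big|\frac{\nabla_\varpi f_2}{\partial_tf_2}-\frac{\nabla_\varpi f_3}{\partial_tf_3}\Big|\sim\omega_2\,\frac{|n_2-n_3|}{\omega_2\omega_3}\gtrsim1.$$
So the two rescaled functions have uniformly independent differentials. The part of the box where $|f_2|,|f_3|\lesssim\kappa$ therefore has measure
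$$\lesssim\omega_2^2\cdot\frac{\kappa}{\omega_2^2}\cdot\frac{\kappa}{\omega_3^2}=\kappa^2\omega_3^{-2}.$$

It remains to count the boxes. From a point of the set, follow the generators with directions $n_1$ and $n_2$ back to time $t_2$. This gives $|z(t_2,\varpi)-z_2|\lesssim\omega_2$. Since $|t_1-t_2|\ge\eta$, the variable $\varpi$ is confined to a set of diameter $O(\omega_2/\eta)$. Thus $O(\eta^{-2})$ boxes suffice. $\Box$

*Proof of Theorem 2.* By Hölder's inequality and (13), it is enough to treat $p=q=4$. Suppose that $\|f\|=1$ and $\|\mathcal Sf\|_{L^4(\mu)}\ge\delta$, with $\delta\le\frac12$. Write $x\lessapprox y$ for $x\le\delta^{-C}y$, and $x\approx y$ if this holds in both directions. We must show that $\|f\|_*\gtrapprox1$.

*Step 1: choice of a level set.* Split $T=\mathcal S\mathcal S^*$ into pieces $T_\tau$, with $\tau$ dyadic, by restricting its kernel to $\tau\le|t-t'|<2\tau$. Then
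$$\|T_\tau\|_{L^1\to L^\infty}\lesssim\tau^{-1},\qquad\|T_\tau\|_{L^2\to L^2}\lesssim\tau,\qquad\|T_\tau\|_{L^2\to L^4}\lesssim\tau^{1/2}. \tag{15}$$
The first bound is (12), and the second follows from unitarity. The third follows from (13) and Minkowski's inequality on time intervals of length $\tau$.

We now argue as in Bak and Seeger [1]. If $|H|\le1_E$ and $|H'|\le1_{E'}$, the first and third bounds give, after summing in $\tau$,
$$|\langle TH,H'\rangle|\lesssim\mu(E)^{2/3}\mu(E')^{5/6}.$$
Real interpolation with the adjoint bound gives $T:L^{4/3,2}\to L^{4,2}$. Hence $\|\mathcal Sf\|_{L^{4,2}}\lesssim1$, and so $\|\mathcal Sf\|_{L^{4,\infty}}\gtrsim\delta^2$. There are therefore a set $E$ and a number $\alpha$ with
$$|\mathcal Sf|\ge\alpha\ \text{ on }E,\qquad\alpha^4\mu(E)\approx1.$$

*Step 2: choice of a time scale.* Let $H=1_E\,\mathcal Sf/|\mathcal Sf|$. Then
$$\mu(E)^{3/2}\approx\alpha^2\mu(E)^2\le\langle TH,H\rangle.$$
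By (15), $|\langle T_\tau H,H\rangle|\lesssim\min(\tau^{-1}\mu(E)^2,\tau\mu(E))$. So for some $\tau$,
$$\tau\approx\mu(E)^{1/2}\approx\alpha^2\mu(E),\qquad|\langle T_\tau H,H\rangle|\gtrapprox\tau^{-1}\mu(E)^2. \tag{16}$$

Normalize $\mu$ on $E$ to a probability measure. Say that $z'$ is *linked* to $z$ if $\tau\le t-t'<2\tau$ and $z$ is within $\ell h$ of the forward cone of $z'$. If $\ell$ is a large power of $1/\delta$, then (12) and (16) show that a random pair in $E$ is linked with probability $\gtrapprox1$.

For a time interval $I$, the $L^2$ bound gives $\alpha^2\mu(E\cap\{t\in I\})\le|I|$. So an interval of length $\eta\tau$ has probability $\lessapprox\eta$.

*Step 3: three cones.* Choose $z,z_1,z_2,z_3\in E$ independently. By Hölder's inequality, all three $z_i$ are linked to $z$ with probability $\gtrapprox1$. If $\eta$ is a large power of $\delta$, this remains true when we also require their times to be $\eta\tau$-separated.

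Put $\omega_0=\delta^{-C_1}(h/\tau)^{1/2}$ with $C_1$ large, and suppose first that $\omega_0\le1$. Fix $z_1,z_2,z_3$. Make an affine change of variables that preserves $t$ and makes the metric Minkowskian at $z_1$, and then dilate by $1/\tau$. Since $\tau\le t_0$ is small, Lemma 3.1 applies with $\kappa\sim\ell h/\tau$. The linked points $z$ at which the three directions are $\omega_0$-separated thus have probability
$$\lesssim\frac{h^{-2}\tau^4}{\mu(E)}\,\eta^{-2}\Big(\frac{\ell h}\tau\Big)^3\omega_0^{-2}\lessapprox\frac{h}{\tau\omega_0^2}=\delta^{2C_1}.$$
This is negligible when $C_1$ is large.

So, with probability $\gtrapprox1$, two of the $z_i$ are linked to $z$ with directions within $\omega_0$ of each other. By Fubini's theorem we may fix $z$ and one of these two points. It follows that a proportion $\gtrapprox1$ of $E$ lies in a tube around a null geodesic. This tube has duration $O(\tau)$ and radius
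$$O(\tau\omega_0+\ell h)\lessapprox\sqrt h.$$
If instead $\omega_0>1$, then $\tau\lessapprox h$. All points linked to a given $z$ then lie in such a tube, and the same conclusion holds.

By (16), the integral of $|\mathcal Sf|^2d\mu=|BU(t)f|^2dx\,dt$ over the tube is $\gtrapprox\tau$. Some section of the tube therefore carries mass $\gtrapprox1$. That section is covered by $\lessapprox1$ balls of radius $\sqrt h$, so $\|f\|_*\gtrapprox1$. $\Box$

### 3.2 The truncated propagator

**THEOREM 3.** *Uniformly in $h$,*
$$\sum_{N\ge0}\|\mathcal SV^Nf\|_{p,q}^2\lesssim\|f\|^2. \tag{17}$$
*If $y_0=0$ and $y_j=Vy_{j-1}+(1-\widehat\chi)z_j+d_j+d_j'$, then*
$$\Big(\sum_j\|\mathcal Sy_j\|_{p,q}^p\Big)^{1/p}\lesssim\|z\|_{\ell^2L^2}+\|d\|_{\ell^1L^2}+\log(1/h)\,\|d'\|_{\ell^2L^2}. \tag{18}$$

*Proof.* Let $N\le N_0=\lfloor\epsilon\log(1/h)\rfloor$. Take a unit vector $f$ supported in a ball of radius $\sqrt h$. By (11),
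$$\|V^{*N}U(-t)Bf\|_*\lesssim e^{-cN}.$$
Theorem 2 then gives $\|\mathcal SV^{*N}U(-t)Bf\|_{p,q}\lesssim e^{-c\vartheta N}$. By duality this says that
$$\|V^N\mathcal S^*H\|_*\lesssim e^{-c\vartheta N}\|H\|_{p',q'}.$$
A second application of Theorem 2 yields
$$\|\mathcal SV^N\mathcal S^*H\|_{p,q}\lesssim e^{-c\vartheta^2N}\|H\|_{p',q'}. \tag{19}$$

Since $V$ is a contraction, induction on the number of terms shows that, for any vectors $f_N$,
$$\Big\|\sum_{N=0}^{N_0}V^{*N}f_N\Big\|^2\le2\sum_{N\le N'}|\langle V^{N'-N}f_N,f_{N'}\rangle|.$$
Take $f_N=\mathcal S^*H_N$ and use (19). By duality we obtain (17) with the sum restricted to $N\le N_0$.

As in [2], estimates on logarithmic time intervals now suffice. We apply the restricted estimate to each $V^{kN_0}f$ and use $\sum_k\|V^{kN_0}\|^2\lesssim1$, which follows from (10). This proves (17).

In (18), the contribution of $d$ is bounded by (17) and Minkowski's inequality. The contribution of $d'$ is bounded by (13), since (10) gives $\sum_N\|V^N\|\lesssim\log(1/h)$.

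For the remaining term we repeat the argument of Christ and Kiselev [4], because $V$ is not invertible. Put $z(s)=z_{\lceil s\rceil}$ and normalize $\int\|z\|^2ds=1$. The term in question is
$$\int_0^NV^{N-\lceil s\rceil}(1-\widehat\chi)z(s)\,ds.$$
Let $I$ be an interval to the left of $N$, and let $n=\lceil\sup I\rceil$. By the dual of (9), the contribution of $I$ has the form $V^{N-n}y^I$ with $\|y^I\|\le\|z\|_{L^2(I)}$.

For each $k\ge0$, pull back the dyadic intervals of length $2^{-k}$ by the map $s\mapsto\int_0^s\|z\|^2$. Up to a set where $z$ vanishes, $[0,N]$ is a disjoint union of such intervals, with at most one from each generation. By (17), generation $k$ contributes at most a constant times $(2^k2^{-kp/2})^{1/p}$ to the left side of (18). This is summable because $p>2$. $\Box$

### 3.3 The wave equation

**THEOREM 4.** *Let $|a|<M$, $2<p\le\infty$ and $\frac1p+\frac1q=\frac12$. There is a constant $C$, depending on $M$, $a$, $p$ and the coordinates of §1.1, such that every finite-energy solution of (1) satisfies*
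$$\|\partial u\|_{L^p([0,\infty);\dot H^{-2/p}_q(\Sigma))}\le C\big(\|\partial u(0)\|_{L^2(\Sigma)}+\|F\|_{L^1([0,\infty);L^2(\Sigma))}\big).$$
*Consequently (3) holds for every admissible pair.*

*Proof.* By Duhamel's formula and density, we may take $u$ as in §2.1. The case $p=\infty$ is contained in (5).

On $r\ge r_+$ write $1=\zeta_0+\zeta+\zeta_\infty$. Here $\zeta_\infty$ is supported where $r$ is large, and $\zeta_0\in C_c^\infty((r_e,\infty))$ vanishes near $[r_1,r_2]$. For functions with fixed compact support, the norms of $\dot H^{-2/p}_q$ and $H^{-2/p}_q$ are equivalent.

*The part $\zeta_0u$.* By (5), both $\partial(\zeta_0u)$ and $\Box_g(\zeta_0u)$ are bounded in $L^2L^2$. We apply the local Strichartz estimates for smooth metrics [15] on unit time intervals, and sum using $\ell^2\subset\ell^p$. The same local estimates control $\zeta u$ for $0\le t\le1$.

*The part $\zeta_\infty u$.* We use the following case of a theorem of Metcalfe and Tataru [14], as is done in [13, 20]. Consider a stationary wave operator on $\mathbb R^{1+3}$ with no zeroth-order term. Suppose it equals the flat operator for $|x|\le R$. Suppose also that its second- and first-order coefficients differ from the flat ones by symbols of orders $-1$ and $-2$, with bounds independent of $R$. Then for $R$ large, (3) holds for all admissible pairs, and the source may also contain an $L^2L^2$ term with fixed compact spatial support.

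Near infinity, $\Box_g$ agrees with such an operator. By (5), $\Box_g(\zeta_\infty u)$ is such a source. This controls $\zeta_\infty u$.

*The part $\zeta u$.* The derivatives of $v$ are obtained from $w_\pm$ by operators of order $\frac12$. By the Littlewood–Paley inequality on $X$, and since $p,q\ge2$, it suffices to prove that
$$h^{2/p-1/2}\|Bw\|_{L^pL^q}=O^*(1). \tag{20}$$
Bounded frequencies are controlled by Lemma 2.1, so we take $h$ small.

For a function $y(t)$, write $y_j=y(jt_0)$ and $G=(D_t+P)y$. Duhamel's formula on each interval $[jt_0,(j+1)t_0]$ shows that $\|y\|_{L^2L^2}$ and $\|(y_j)\|_{\ell^2L^2}$ bound each other, up to a multiple of $\|G\|_{L^2L^2}$. With (13) it also gives
$$h^{2/p}\|By\|_{L^pL^q}\lesssim\Big(\sum_j\|\mathcal Sy_j\|_{p,q}^p\Big)^{1/p}+\|G\|_{L^2L^2}. \tag{21}$$

The operator $B(1-\operatorname{Op}\psi)$ is microlocalized away from $\Gamma$. Its contribution to (20) is therefore controlled by Lemma 2.2, (13) and (21). It remains to treat
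$$y=h^{-1/2}\operatorname{Op}(\psi)w.$$

Suppose that (7) holds with $\gamma=0$ or $\gamma=\frac12$. Then $y$ is $O^*(h^{\gamma-1})$ in $L^2L^2$. The principal symbol of $[P,\operatorname{Op}\psi]$ vanishes on $\mathcal N$. So by Lemmas 2.1 and 2.2, $G=(D_t+P)y$ is a sum of three terms, with the following bounds in $L^2L^2$:

- a term $O^*(1)$ supported in $0\le t\le1$;
- a term $O^*(1)$ microlocalized outside $\mathcal N$;
- a term $O^*(h^\gamma)$.

We now treat the cutoff as a source. Multiplying Duhamel's formula on $[(j-1)t_0,jt_0]$ by $\widehat\chi$ gives
$$y_j=Vy_{j-1}+(1-\widehat\chi)y_j+i\widehat\chi\int_{(j-1)t_0}^{jt_0}U(jt_0-s)G(s)\,ds.$$
In the integral, the first part of $G$ affects only boundedly many $j$. The second part gains a factor $h$, because $\Phi_s(\operatorname{supp}\chi)\Subset\mathcal N$ for $|s|\le t_0$.

Choose $\chi_0$ equal to $1$ near $\Gamma_0$ and supported where $\chi=1$. Put $z_j=(1-\operatorname{Op}\chi_0)y_j$. By Lemma 2.2, $\|z\|_{\ell^2L^2}=O^*(1)$. By (4),
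$$(1-\widehat\chi)y_j=(1-\widehat\chi)z_j+O(h\|y_j\|).$$
Altogether $y_0=0$ and
$$y_j=Vy_{j-1}+(1-\widehat\chi)z_j+d_j+d_j', \tag{22}$$
where
$$\|z\|_{\ell^2L^2}+\|d\|_{\ell^1L^2}=O^*(1),\qquad\|d'\|_{\ell^2L^2}=O^*(h^\gamma).$$

We use (22) twice. First take $\gamma=0$, which Lemma 2.1 allows. By (10), $y$ is $O^*(\log(1/h))$ in $L^2L^2$. By Lemma 2.2 the same is true of $h^{-1/2}Bw$. This holds for both signs, so (7) holds with $\gamma=\frac12$.

Now take $\gamma=\frac12$. Since $h^{1/2}\log(1/h)$ is bounded, (18) shows that the right side of (21) is $O^*(1)$. This proves (20). The non-sharp estimates follow by Sobolev embedding. $\Box$

**Remark 1.** Theorem 4 takes the source in $L^1L^2$. Sources in the other dual Strichartz spaces, which [13, 20] allow for non-sharp pairs, are not treated here. No uniformity is claimed as $|a|\to M$.

We conclude with the energy-critical equation
$$\Box_gu=\pm u^5. \tag{23}$$
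The following result extends those of [13, 20] to the whole subextremal range.

**THEOREM 5.** *Let $|a|<M$. If $\|\partial u(0)\|_{L^2(\Sigma)}$ is sufficiently small, then (23) has a unique solution on $[0,\infty)\times\Sigma$ with $\partial u\in C_tL^2\cap L^\infty L^2$ and $u\in L^5L^{10}$.*

*Proof.* The proof of Theorem 4, with $(p,q)=(5,\frac{10}3)$, bounds an extension to $\mathbb R^3$ of the solution of (1) in $L^5\dot H^{3/5}_{10/3}\subset L^5L^{10}$. Moreover,
$$\|u^5-\tilde u^5\|_{L^1L^2}\lesssim\big(\|u\|_{L^5L^{10}}+\|\tilde u\|_{L^5L^{10}}\big)^4\|u-\tilde u\|_{L^5L^{10}}.$$
So the Duhamel map is a contraction on a small ball of $L^5L^{10}$. Uniqueness in the stated class follows from the same inequality on short time intervals. $\Box$
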